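# Convergence of the Hegselmann–Krause dynamics with a continuum of agents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blondel, Hendrickx and Tsitsiklis conjectured that the Hegselmann–Krause opinion dynamics with a continuum of agents converges to an equilibrium. We prove this in every dimension and for every bounded measurable initial state. Almost every opinion travels a path of finite length. The proof adapts an argument of Wachsmuth for iterative hard thresholding and combines it with a new weighted energy inequality.

The same estimate shows that $n$ agents starting in a ball of radius $R$ freeze within $O((1+R^2)n^2)$ steps, in any dimension. We also disprove the companion conjecture that regular initial states always lead to stable equilibria.

## 1. Introduction

Let $(\Omega,\mu)$ be a probability space of agents, and let $x_0:\Omega\to\mathbb R^d$ be bounded and measurable. The Hegselmann–Krause dynamics [1] is

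$$
x_{t+1}(\alpha)=\frac1{\mu(N_t(\alpha))}\int_{N_t(\alpha)}x_t\,d\mu,
\qquad
N_t(\alpha)=\{\beta:\ |x_t(\alpha)-x_t(\beta)|<1\},
\tag{1}
$$

where $|\cdot|$ is the Euclidean norm. An agent with $\mu(N_t(\alpha))=0$ does not move. We write $a_t(\alpha,\beta)$ for the indicator of $\beta\in N_t(\alpha)$, and call the pairs with $a_t=1$ *edges*.

The uniform measure on $n$ points gives the classical model. Lebesgue measure on $[0,1]$ gives the continuum model of Blondel, Hendrickx and Tsitsiklis [2, 3].

An *equilibrium* is a state that, outside a null set, takes finitely many values at pairwise distances at least $1$. The values of positive mass are called *clusters*.

### Previous results

**Convergence.** Finitely many agents reach an equilibrium in finite time. For the continuum model with $d=1$, convergence was conjectured in [2, 3]. It is proved in [3] that $x_{t+1}-x_t\to0$ in measure and that $x_t$ approaches the *set* of equilibria. This leaves open the possibility that clusters drift forever. Wedin and Hegarty [4] constructed a regular initial state that does not reach consensus, and recorded convergence as a fundamental open conjecture.

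Convergence is known for variants with symmetric interaction weights, by work of Blondel, Hendrickx and Tsitsiklis [5], Canuto, Fagnani and Tilli [6], and Hendrickx and Olshevsky [7]. The denominator in (1) destroys this symmetry: the mean opinion is not conserved, and the variance can increase. The failure of the symmetric methods for (1) is noted in [5]. To my knowledge the conjecture has remained open, even for $d=1$.

**Freezing time.** For $n$ agents, the freezing time is the first $t$ with $x_{t+1}=x_t$. Its worst case is $\Omega(n^2)$ [8, 9], and it is $O(n^3)$ for $d=1$ [8, 10]. For $d\ge2$ the best known bound is Martinsson's $O(n^4)$ [11]; see the survey [12].

**Stability.** For $d=1$, an equilibrium that is stable under the addition of a small mass of agents must satisfy

$$
|b-c|\ \ge\ 1+\frac{\min(w_b,w_c)}{\max(w_b,w_c)}
\tag{S}
$$

for all distinct clusters $b,c$, where $w_b,w_c$ are their masses [3]. It was conjectured that a regular initial state converges to a stable equilibrium ([2]; see [4, §1]). Here *regular* means that the difference quotients of $x_0:[0,1]\to\mathbb R$ lie between two positive constants.

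Similarly, [3, Conjecture 1] concerns $n$ independent samples from a continuous bounded density with connected support. It asserts that they reach a stable equilibrium with probability tending to $1$.

### New results

Define

$$
D_t=\iint a_t(\alpha,\beta)\,|x_t(\alpha)-x_t(\beta)|^2\,d\mu(\alpha)\,d\mu(\beta),
\qquad K_R=(332R+3)^2 .
$$

**Theorem 1.** Let $d\ge1$ and $|x_0|\le R$.

1. We have $\displaystyle\sum_{t\ge0}D_t\le K_R$ and $\displaystyle\sum_{t\ge0}\|a_{t+1}-a_t\|_{L^1(\mu\otimes\mu)}\le 2K_R+1$.
2. For almost every $\alpha$, $\displaystyle\sum_{t\ge0}|x_{t+1}(\alpha)-x_t(\alpha)|<\infty$.
3. The almost everywhere limit $x_\infty=\lim_t x_t$ is an equilibrium.

This proves the convergence conjecture. The constants do not depend on $d$ or $\mu$, which leads to the next result.

**Theorem 2.** Suppose that $n$ agents start in a ball of radius $R$ in $\mathbb R^d$. Then the freezing time is at most $K_Rn^2+n-1$.

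For $d\ge2$ this improves the $O(n^4)$ bound whenever $R=o(n)$. It gives $O(n^2)$ when the opinion space is a fixed bounded set. No improvement is claimed for $d=1$ or for $R$ of order $n$.

Theorems 1 and 2 also hold, with the same proofs, if neighbours are defined by distance $\le1$. With that convention, a limit having two clusters at distance exactly $1$ would not be a fixed point.

**Theorem 3.** Let $d=1$.

1. Suppose that the law of $x_0$ has no atoms and that its support is a compact interval. Then $x_\infty$ satisfies (S), unless it consists of exactly two clusters at distance less than $2$.
2. There are a compact interval $I$ and a nonempty weakly open set $\mathcal U$ of probability measures on $I$ with the following property. Every initial law in $\mathcal U$ leads by time $5$ to a two-cluster equilibrium violating (S).

Part 2 disproves both stability conjectures stated above.

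### The idea

Wachsmuth [13, §3.2] met a similar obstacle for iterative hard thresholding. In finite dimensions the support of the iterates is eventually constant, but this argument fails on a non-atomic space. He observed that thresholded values are either $0$ or bounded away from $0$. A summable *quadratic* quantity therefore controls the *measure* of the set where the support changes. The indicators of the supports then have summable increments in $L^1$, and this replaces eventual constancy.

We apply this idea on the space of pairs of agents. The identity

$$
\min(|z|^2,1)=\min_u\big(|z-u|^2+\mathbf 1_{u\ne0}\big)
$$

has the hard threshold $u=z\mathbf 1_{|z|\ge1}$ as a minimizer. Thus $1-a_t$ is the support indicator of the thresholded opinion differences. An edge that disappears must reach length at least $1$, and we will see that the measure of such edges is at most $D_t$.

The known energy inequality does not make $D_t$ summable. Section 3 proves summability by weighting the energy with a suitable quadratic function of position. Section 4 carries out the thresholding argument and deduces convergence.

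## 2. Notation and basic identities

Averaging preserves the bound $|x_t|\le R$. Put $\rho_t(\alpha)=\mu(N_t(\alpha))$.

Partition the ball of radius $R$ into finitely many Borel sets of diameter less than $1$, say $M$ of them. Agents whose opinions lie in the same set are neighbours. Hence $\rho_t>0$ almost everywhere, and

$$
\int\rho_t^{-1}\,d\mu\le M .
\tag{2}
$$

We discard the null set of agents for which some $\rho_t$ vanishes.

Fix a time $t$. We drop the index $t$, use a prime for time $t+1$, and write $x_\alpha$ for $x(\alpha)$. For a function $f$ on $\Omega^2$, put

$$
f^*(\alpha,\beta)=f(\beta,\alpha),\qquad
\langle f\rangle=\iint a f\,d\mu\,d\mu .
$$

The bracket always uses the edges at time $t$. Since $a$ is symmetric, $\langle f^*\rangle=\langle f\rangle$.

Let $v=x'-x$, so that $|v|\le1$. Define the following functions of $(\alpha,\beta)$:

$$
z=x_\alpha-x_\beta,\qquad
m=\tfrac12(x_\alpha+x_\beta),\qquad
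s=v_\alpha+v_\beta,\qquad
\xi=x'_\alpha-x_\beta .
$$

Set

$$
D=\langle|z|^2\rangle,\qquad Q=\langle|s|^2\rangle,\qquad V=\langle|\xi|^2\rangle .
$$

Let $\sigma_\alpha^2=\rho_\alpha^{-1}\int_{N_\alpha}|x_\beta-x'_\alpha|^2\,d\mu(\beta)$ be the variance of the opinions seen by $\alpha$. Then $V=\int\rho\sigma^2\,d\mu=\langle\sigma_\alpha^2\rangle$.

The update rule says that $\xi(\alpha,\cdot)$ has mean zero on $N_\alpha$. Therefore

$$
\langle h_\alpha\cdot\xi\rangle=0
\quad\text{for every bounded measurable }h:\Omega\to\mathbb R^d .
\tag{3}
$$

Expanding the squares of $z=\xi-v_\alpha$ and $x_\beta=x'_\alpha-\xi$ gives

$$
V\le D,\qquad \langle|x'_\alpha|^2-|x_\alpha|^2\rangle=-V .
\tag{4}
$$

Put $e=2v_\alpha\cdot\xi$. Since $2v_\alpha=s+z'-z$ and $2\xi=s+z'+z$, we have

$$
e=\tfrac12\big(|s+z'|^2-|z|^2\big),\qquad
e^*=\tfrac12\big(|s-z'|^2-|z|^2\big).
$$

Consequently

$$
e+e^*=|s|^2+|z'|^2-|z|^2,\qquad e-e^*=2s\cdot z' .
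\tag{5}
$$

By (3), $\langle e\rangle=\langle e^*\rangle=0$, so

$$
\langle|z'|^2\rangle=D-Q\le D .
\tag{6}
$$

Finally, define

$$
G=\iint(1-|z|^2)_+\,d\mu\,d\mu\in[0,1],
\qquad
r=(1-|z'|^2)_+-a\,(1-|z'|^2)\ge0 .
$$

Since $G=\langle1-|z|^2\rangle$, identity (6) gives

$$
G'-G=Q+\iint r\,d\mu\,d\mu,
\qquad\text{and hence}\qquad \sum_tQ_t\le1 .
\tag{7}
$$

This is the known decrease of the energy $1-G$; see [3, 11, 14].

## 3. Summability of $D_t$

We first bound $D$ in terms of $Q$ and $V$, and then bound the sum of the $V_t$.

**Lemma 4.** $D\le Q+54V$.

*Proof.* We claim that on every edge

$$
|z'|^2\le 9\big(|\xi|^2+|\xi^*|^2\big)+18\big(\sigma_\alpha^2+\sigma_\beta^2\big).
\tag{8}
$$

The claim is symmetric in $\alpha$ and $\beta$, so assume $\rho_\alpha\le\rho_\beta$. Since $z'=v_\alpha-\xi^*$, we have $|z'|\le1+|\xi^*|$.

If $|\xi^*|\ge\frac12$, then $|z'|^2\le9|\xi^*|^2$. If $|\xi^*|<\frac12$ and $\sigma_\beta^2\ge\frac18$, then $|z'|^2\le\frac94\le18\sigma_\beta^2$.

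In the remaining case, $|x'_\beta-x_\alpha|<\frac12$ and $\sigma_\beta^2<\frac18$. Let

$$
E=\{\gamma\in N_\beta:\ |x_\gamma-x'_\beta|<\tfrac12\}.
$$

The triangle inequality gives $E\subset N_\alpha\cap N_\beta$. Chebyshev's inequality gives $\mu(E)\ge\rho_\beta/2\ge\rho_\alpha/2$. Let $c$ be the mean of $x$ on $E$. By Jensen's inequality,

$$
|c-x'_\alpha|^2\le\frac{\rho_\alpha\sigma_\alpha^2}{\mu(E)}\le2\sigma_\alpha^2,
$$

and likewise $|c-x'_\beta|^2\le2\sigma_\beta^2$. Thus $|z'|^2\le4(\sigma_\alpha^2+\sigma_\beta^2)$, which completes the proof of (8).

Integrating (8) over the edges and using (6) gives $D-Q\le54V$. ∎

Now define the weight

$$
W=|m|^2+\tfrac18|z|^2
=\tfrac12\big(|x_\alpha|^2+|x_\beta|^2\big)-\tfrac18|z|^2\ \in[0,R^2],
$$

and put

$$
F=\iint(1-|z|^2)_+\,W\,d\mu\,d\mu,\qquad \Phi=F+R^2(1-G).
$$

Since $0\le F\le R^2G$, we have $0\le\Phi\le R^2$. The coefficient $\frac18$ is chosen so that every error term in the next proof contains a factor $s$.

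**Lemma 5.** $V\le\Phi-\Phi'+\frac18Q+6R\sqrt{QD}$.

*Proof.* By the definition of $r$,

$$
F'-F=\iint rW'\,d\mu\,d\mu+\langle W'-W\rangle+\big\langle|z|^2W-|z'|^2W'\big\rangle .
\tag{9}
$$

The first term is at most $R^2\iint r$. By (4), (6) and the second formula for $W$, the second term equals $-V+Q/8$.

For the third term, put $g_\alpha=\frac12(|x_\alpha|^2+|x'_\alpha|^2)$ and

$$
\bar g=\tfrac12(g_\alpha+g_\beta)
=\tfrac12\big(|m|^2+|m'|^2\big)+\tfrac18\big(|z|^2+|z'|^2\big).
$$

Note that $0\le\bar g\le R^2$. Direct expansion gives

$$
|z|^2W-|z'|^2W'
=\big(|z|^2-|z'|^2\big)\bar g-\tfrac12\big(|z|^2+|z'|^2\big)\big(|m'|^2-|m|^2\big).
\tag{10}
$$

By (5),

$$
\begin{aligned}
\big(|z|^2-|z'|^2\big)\bar g
&=|s|^2\bar g-(e+e^*)\bar g\\
&=|s|^2\bar g-(e\,g_\alpha+e^*g_\beta)+(s\cdot z')(g_\alpha-g_\beta).
\end{aligned}
\tag{11}
$$

Applying (3) with $h=2gv$ shows that $\langle e\,g_\alpha\rangle=\langle e^*g_\beta\rangle=0$.

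On an edge we have $|z|\le1$ and $|z'|\le3$. Hence

$$
|g_\alpha-g_\beta|=|m\cdot z+m'\cdot z'|\le4R,
\qquad |z|^2+|z'|^2\le|z|+3|z'| .
$$

Also $\big||m'|^2-|m|^2\big|=\frac12|s\cdot(m+m')|\le R|s|$. Substituting these bounds in (10) and (11), we get

$$
\begin{aligned}
\big\langle|z|^2W-|z'|^2W'\big\rangle
&\le R^2Q+R\,\big\langle|s|\big(\tfrac12|z|+\tfrac{11}2|z'|\big)\big\rangle\\
&\le R^2Q+6R\sqrt{QD}.
\end{aligned}
$$

The last step uses Cauchy–Schwarz and (6). Together with (7) and (9), this gives

$$
F'-F\le R^2(G'-G)-V+\tfrac18Q+6R\sqrt{QD},
$$

which is the assertion. ∎

**Proposition 6.** $\sum_tD_t\le K_R$.

*Proof.* Fix $T<\infty$ and let $S=\sum_{t<T}D_t$. Sum Lemma 5 over $t<T$, using $0\le\Phi\le R^2$, the bound $\sum_tQ_t\le1$, and Cauchy–Schwarz. This gives

$$
\sum_{t<T}V_t\le R^2+\tfrac18+6R\sqrt S .
$$

Lemma 4 then yields $S\le8+54R^2+324R\sqrt S$. Therefore

$$
\sqrt S\le324R+\sqrt{8+54R^2}\le332R+3 .
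$$

Let $T\to\infty$. ∎

## 4. Proof of Theorem 1

**Step 1: the graphs converge.** On a disappearing edge we have $|z'|\ge1$. By (6),

$$
\iint a(1-a')\,d\mu\,d\mu\le\langle|z'|^2\rangle\le D .
$$

Indicators satisfy $|a'-a|=(a'-a)+2a(1-a')$, and the first term telescopes in time. Hence

$$
\sum_t\|a_{t+1}-a_t\|_{L^1}\le1+2\sum_tD_t\le1+2K_R .
\tag{12}
$$

Together with Proposition 6, this proves part 1.

**Step 2: the neighbourhood masses have positive limits.** We have $\|\rho_{t+1}-\rho_t\|_{L^1(\mu)}\le\|a_{t+1}-a_t\|_{L^1}$. By (12), $\sum_t|\rho_{t+1}-\rho_t|$ is finite almost everywhere, so $\rho_t$ converges almost everywhere to some $\rho_\infty$. Fatou's lemma and (2) give $\int\rho_\infty^{-1}d\mu\le M$. Thus $\rho_\infty>0$ almost everywhere.

**Step 3: the paths have finite length.** Let $(\alpha,\beta)$ be an edge. By the update rule,

$$
\rho_\alpha(x'_\alpha-x'_\beta)
=\int\big(\mathbf 1_{N_\alpha}-\mathbf 1_{N_\beta}\big)(\gamma)\,(x_\gamma-x'_\beta)\,d\mu(\gamma).
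$$

For $\gamma\in N_\alpha\cup N_\beta$ we have $|x_\gamma-x'_\beta|\le3$. So $\rho_\alpha|z'|\le3\mu(N_\alpha\triangle N_\beta)$.

We now use the threshold gap a second time, in the form $1-a(\beta,\gamma)\le|x_\beta-x_\gamma|^2$:

$$
\begin{aligned}
\langle\mu(N_\alpha\triangle N_\beta)\rangle
&=2\iiint a(\alpha,\beta)\,a(\alpha,\gamma)\,\big(1-a(\beta,\gamma)\big)\,d\mu^{\otimes3}\\
&\le2\iiint a(\alpha,\beta)\,a(\alpha,\gamma)\,|x_\beta-x_\gamma|^2\,d\mu^{\otimes3}\\
&=4\int\rho^2\sigma^2\,d\mu\ \le\ 4V .
\end{aligned}
$$

By (4), it follows that

$$
\langle\rho_\alpha|z'|\rangle\le12D .
\tag{13}
$$

The next displacement $v'$ satisfies $\rho'_\alpha v'_\alpha=-\int a'z'\,d\mu(\beta)$. Since $|z'|\le1$ wherever $a'=1$, we have $a'|z'|\le a|z'|+|a'-a|$. Multiply this by $\rho_\alpha\le1$, integrate, and use (13):

$$
\int\rho\,\rho'\,|v'|\,d\mu\le12D+\|a'-a\|_{L^1}.
$$

Summing over time gives

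$$
\int\sum_{t\ge0}\rho_t\,\rho_{t+1}\,|x_{t+2}-x_{t+1}|\,d\mu\le14K_R+1 .
$$

The series under the integral is therefore finite almost everywhere. By Step 2, $\rho_t\rho_{t+1}\to\rho_\infty^2>0$ almost everywhere. This proves part 2.

**Step 4: the limit is an equilibrium.** By Proposition 6, $a_t|z_t|^2\to0$ for almost every pair $(\alpha,\beta)$. If such a pair has $|x_\infty(\alpha)-x_\infty(\beta)|<1$, then $a_t=1$ for all large $t$, so $x_\infty(\alpha)=x_\infty(\beta)$.

Let $\nu_\infty$ be the law of $x_\infty$. We have shown that $\nu_\infty\otimes\nu_\infty$ gives no mass to the open set $\{(p,q):0<|p-q|<1\}$. Distinct points of the support of $\nu_\infty$ are therefore at least $1$ apart. The support is bounded, so it is finite. ∎

## 5. Proof of Theorem 2

Translate so that $|x_0|\le R$, and let $\mu$ be uniform on the $n$ agents. Consider a time $t$ with $x_{t+1}\ne x_t$.

Suppose first that the neighbour relation at time $t$ is transitive. Then each equivalence class moves to its mean, and the number of distinct opinions strictly decreases. This number never increases, so there are at most $n-1$ such times.

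Otherwise, some agent $i$ has neighbours $j,k$ with $|x_j-x_k|\ge1$. Then $|x_i-x_j|^2+|x_i-x_k|^2\ge\frac12$. Each pair is counted in both orders, so $D_t\ge n^{-2}$. By Proposition 6 there are at most $K_Rn^2$ such times. ∎

**Remark.** Theorem 2 also recovers the $O(n^4)$ bound for arbitrary initial states. Start with the closed unit balls around the $n$ opinions. Whenever two balls meet, replace them by a ball containing both, with radius at most the sum of their radii. This ends with disjoint balls of radii at most $n$. After each radius is reduced by $1$, the balls still contain the opinions and are more than $2$ apart. They therefore hold subsystems that never interact, each with $R\le n$.

## 6. Proof of Theorem 3

For a compactly supported probability measure $\nu$ on $\mathbb R$, let $\Psi_\nu(u)$ be the mean of $\nu$ on $(u-1,u+1)$. It is defined whenever this interval has positive mass. If $\nu_t$ is the law of $x_t$, then $x_{t+1}=\Psi_{\nu_t}\circ x_t$. We use two elementary facts.

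**(M)** The mean of $\nu$ on an interval is nondecreasing in each endpoint. In particular, $\Psi_\nu$ is nondecreasing.

**(C)** Suppose that $\nu^k\to\nu$ weakly on a compact interval and that $u_k\to u$. If $\nu((u-1,u+1))>0$ and $\nu(\{u-1,u+1\})=0$, then $\Psi_{\nu^k}(u_k)\to\Psi_\nu(u)$. Indeed, both the mass and the first moment of the interval converge.

### Part 1

Once convergence is known, we can use the idea of [3] that agents near the centre of mass of two clusters become trapped. In [3], (S) is obtained for regular states under the assumptions that the dynamics converges and that the range always exceeds $2$.

A single cluster satisfies (S), and so do two clusters at distance at least $2$. We may therefore assume that there are at least three clusters. The convex hulls of the supports decrease with time, so every $\nu_t$ has support of diameter at least $2$.

We claim that every $\nu_t$ is atomless with interval support. Suppose this holds at time $t$, with support $[l,h]$. Then $\Psi_{\nu_t}$ is continuous on $[l,h]$ by (C). Since $h-l\ge2$, any increase of $u$ strictly increases at least one of $\max(l,u-1)$ and $\min(h,u+1)$. So $\Psi_{\nu_t}$ is strictly increasing on $[l,h]$, and the claim holds at time $t+1$.

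Suppose that clusters $b<c$ violate (S). Then $c-b<2$, so no cluster lies between them. Their centre of mass $y$ satisfies

$$
\max(y-b,\ c-y)=(c-b)\,\frac{\max(w_b,w_c)}{w_b+w_c}<1 .
$$

All other clusters are at distance greater than $1$ from $y$. Choose a compact interval $J\subset(b,c)$, with $y$ in its interior, on which these strict distance inequalities persist.

By Theorem 1 and (C), $\Psi_{\nu_t}\to y$ uniformly on $J$. Hence there is $t_0$ such that $\Psi_{\nu_t}(J)\subset J$ for all $t\ge t_0$. The support of $\nu_{t_0}$ contains $[b,c]$, so $\nu_{t_0}(J)>0$. A positive mass of agents therefore has its limit in $J$. But $J$ contains no cluster, a contradiction. ∎

### Part 2

**A system of nine atoms.** Let $\varepsilon>0$ be small. Write $\mathsf L(p)$ for a *low* position $\varepsilon p+O(\varepsilon^2)$, and $\mathsf H(q)$ for a *high* position $1+\varepsilon q+O(\varepsilon^2)$.

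Low positions all see one another, and so do high positions. For fixed $p\ne q$ and small $\varepsilon$, the distance between $\mathsf L(p)$ and $\mathsf H(q)$ is less than $1$ if $p>q$, and greater than $1$ if $p<q$.

Let $\nu$ be the normalization of the atomic measure given by the column $t=0$ below, with all error terms at time $0$ equal to zero.

| Atom | Mass | $t=0$ | $t=1$ | $t=2$ | $t=3$ | $t=4$ |
|---|---|---|---|---|---|---|
| $A_1$ | $1/3$ | L(−2) | L(0) | L(0) | L(0) | L(0) |
| $A_2$ | $1/3$ | L(0) | L(0) | L(0) | L(0) | L(0) |
| $A_3$ | $1/3$ | L(2) | L(0) | L(0) | L(0) | L(0) |
| $P_0$ | $160\varepsilon^2$ | L(58) | L(10) | L(0) | L(0) | L(0) |
| $P_1$ | $400\varepsilon^2$ | L(70) | L(20) | L(0) | L(0) | L(0) |
| $P_2$ | $160\varepsilon^2$ | H(−1) | L(31) | L(10) | L(0) | L(0) |
| $P_3$ | $160\varepsilon^2$ | H(1) | L(62) | L(20) | L(10) | L(0) |
| $Y$ | $10\varepsilon$ | H(54) | H(30) | H(18) | H(14) | H(18) |
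| $B$ | $10\varepsilon$ | H(62) | H(38) | H(26) | H(22) | H(18) |

Each column follows from the preceding one by two rules, obtained by expanding the weighted mean to first order in $\varepsilon$.

- Suppose an opinion sees $A$-atoms of total mass $\theta>0$ and mean coordinate $\bar p$, and sees exactly $j$ of the atoms $Y,B$. Then it moves to $\mathsf L(\bar p+10j/\theta)$.
- Suppose a high opinion sees no $A$-atom, and sees low $P$-atoms of total mass $\kappa\varepsilon^2$. Then it moves to $\mathsf H(\bar q-\kappa/20)$, where $\bar q$ is the mean coordinate of $Y$ and $B$.

We also follow a massless test opinion $Z$. Its position at time $2$ is defined as the weighted mean of $P_1,P_2,P_3,Y,B$ at time $1$. The same expansions give

$$
Z_2=\mathsf H(34-720/20)=\mathsf H(-2),\qquad Z_3=\mathsf L(20),\qquad Z_4=\mathsf L(10).
$$

At no time does a low coordinate equal a high coordinate, even when $Z$ is included. We can therefore fix $\varepsilon$ so small that the table gives the correct neighbour relations, no distance equals $1$, and the following two statements hold at time $4$.

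**(a)** The intervals $[A_1,Z]$ and $[Y,B]$ have length less than $1$. The distance between them, $1+8\varepsilon+O(\varepsilon^2)$, is greater than $1$.

**(b)** The means and masses of the low group and the high group strictly violate (S). Indeed, the means are $1+18\varepsilon+O(\varepsilon^2)$ apart, while the right side of (S) is $1+20\varepsilon+O(\varepsilon^2)$.

**All nearby laws behave in the same way.** Let $I=[-2\varepsilon,1+62\varepsilon]$, and let $\nu^k$ be any sequence of probability measures on $I$ converging weakly to $\nu$. The weak topology is metrizable, so it suffices to show that $\nu^k$ has the asserted behaviour for all large $k$.

Applying (C) near each atom gives $\nu^k_t\to\nu_t$ for $t\le4$, by induction on $t$. The main point is to show that no agents at all remain between the two groups.

Every point in some neighbourhood of $70\varepsilon$, the initial position of $P_1$, sees the whole of $I$. This neighbourhood is therefore mapped to a single point $\pi_k$, the mean of $\nu^k$. So $\nu^k_1$ has an atom at $\pi_k$, whose mass is asymptotically at least that of $P_1$.

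The points $\pi_k$ tend to the position $\pi$ of $P_1$ at time $1$, and no other atom of $\nu_1$ is at $\pi$. It follows that the restrictions of $\nu^k_1$ to $[\pi_k,\infty)$ and $(\pi_k,\infty)$ converge weakly to the restrictions of $\nu_1$ to $[\pi,\infty)$ and $(\pi,\infty)$, respectively.

Let $l_k$ and $h_k$ be the means of these two restrictions of $\nu_1^k$. Then $l_k\to Z_2$. Also, $h_k$ tends to the mean of $P_2,P_3,Y,B$ at time $1$, which is the position of $Y$ at time $2$. By (M), every agent of the $k$-th system satisfies one of the following:

- $x_1<\pi_k+1$, and then $x_2\le l_k$;
- $x_1\ge\pi_k+1$, and then $x_2\ge h_k$, because its confidence interval extends beyond the right end of $I$.

Now follow four test opinions in the $k$-th system: the two endpoints of $I$ from time $0$, and $l_k,h_k$ from time $2$. By (C), their positions at time $4$ tend to those of $A_1,B,Z,Y$. By (M), all opinions at time $4$ therefore lie within $o(1)$ of $[A_1,Z]\cup[Y,B]$.

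By (a), for large $k$ each of these two groups collapses to its own mean at time $5$. The resulting positions and masses tend to those in (b). So for large $k$ they form a two-cluster equilibrium violating (S). This proves part 2. ∎

**The stability conjectures.** Being weakly open and nonempty, $\mathcal U$ contains a law with a smooth, strictly positive density on $I$. Its quantile function is a regular initial state whose limit is unstable.

The set $\mathcal U$ also contains a law with support $I$ whose density is continuous on all of $\mathbb R$. The empirical measure of $n$ independent samples from this law lies in $\mathcal U$ with probability tending to $1$. The probability of reaching a stable equilibrium therefore tends to $0$, contrary to [3, Conjecture 1]. This does not decide the special case of a uniform initial density.
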